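\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cH{\mathcal{H}}
\def\cS{\mathcal{S}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\Br{\mathrm{Br}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Virtual isotopy and smooth $h$-cobordism]{Virtual isotopy and smooth $h$-cobordism of orientable $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A \emph{virtual isotopy} of a surface in a thickened $3$-manifold $M\times I$ is a sequence of isotopies and of surgeries on $M$ that miss the projection of the surface. One dimension lower, virtually isotopic classical knots are isotopic, both in the smooth and in the Legendrian theory.

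We construct two closed oriented surfaces in $S^4$ that are virtually isotopic and topologically isotopic, but are not joined by any smooth concordance whose exterior is an $h$-cobordism. Surgery on these surfaces gives closed orientable smooth $4$-manifolds that are homeomorphic but not smoothly $h$-cobordant, and we obtain families of such manifolds of every finite size. The obstruction comes from Rochlin's theorem.
\end{abstract}
\maketitle
\leftline{\em \Small 2020 Mathematics Subject Classification. Primary: 57K45, 57R80. Secondary: 57K12, 57K40}
\leftline{\em \Small Keywords: virtual surface knots, $h$-cobordism, Rochlin invariant, Casson--Sullivan invariant}

\section{Introduction}

Let $M$ be a closed oriented $3$-manifold and $I=[-1,1]$. A \emph{surface knot} in $M\times I$ is a closed connected oriented surface $F$ smoothly embedded in the interior. An \emph{elementary modification} of $F$ is an integral Dehn surgery on $M$ along a knot that misses the projection of $F$. \emph{Virtual isotopy} is the equivalence relation generated by elementary modifications, isotopies, and orientation preserving diffeomorphisms of $M$. Virtually isotopic surface knots are also equivalent in Winter's theory of virtual $2$-links~\cite{Winter}. A surface knot in $S^3\times I$ is \emph{classical}; we regard it as a knot in $S^4=D_-\cup (S^3\times I)\cup D_+$, where $D_\pm$ are $4$-balls.

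Kuperberg~\cite{Kuperberg} proved that a virtual link has only one irreducible representative, and Chernov and Sadykov~\cite{ChS} proved the same for virtual Legendrian links. In both theories it follows that virtually isotopic classical knots are isotopic; for smooth knots this goes back to~\cite{GPV}. The question with which \cite{CahnLevi} and \cite{ChS} leave off is whether Legendrian knots keep this property in higher dimensions. We take up the smooth counterpart of that question. It turns out that a virtual isotopy of a surface can preserve the topological knot type and yet change the smooth structure of the exterior so much that the change is visible in dimension five.

\begin{theorem}\label{th:1}
There are classical surface knots $F_0,F_1\subset S^4$ such that
\begin{enumerate}
\item[(a)] $F_0$ and $F_1$ are virtually isotopic;
\item[(b)] $F_0$ and $F_1$ are related by a topological ambient isotopy of $S^4$;
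\item[(c)] no diffeomorphism of $S^4$ takes $F_0$ to $F_1$, and there is no smooth concordance from $F_0$ to $F_1$ in $S^4\times[0,1]$ whose exterior is an $h$-cobordism between the exteriors of $F_0$ and $F_1$.
\end{enumerate}
\end{theorem}

Surgery on these knots leads to our main result.

\begin{theorem}\label{th:2}
For every $n\ge 1$ there are closed connected orientable smooth $4$-manifolds $X_0,\dots,X_n$ that are homeomorphic to each other, while no two of them are smoothly $h$-cobordant. The manifolds are spin, and the conclusion holds for all choices of orientations.
\end{theorem}

\begin{corollary}\label{c:3}
The manifolds in Theorem~\ref{th:2} can be chosen so that the products $X_k\times \R$ are pairwise non-diffeomorphic, and so are the products $X_k\times S^1$.
\end{corollary}

Theorem~\ref{th:2} should be compared with Wall's theorem~\cite{Wall64} that homotopy equivalent closed simply connected smooth $4$-manifolds are smoothly $h$-cobordant. Homeomorphic closed $4$-manifolds that are not smoothly $h$-cobordant are known from the work of Cappell and Shaneson~\cite{CS76} and Kreck~\cite{Kreck}; see the survey~\cite{KPR}. Those examples are non-orientable, and they are told apart by invariants that survive connected sum with $S^2\times S^2$. By a theorem of Gompf~\cite{Gompf}, no such invariant can distinguish homeomorphic orientable manifolds. To our knowledge, Theorem~\ref{th:2} gives the first orientable examples.

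The families in Theorem~\ref{th:2} cannot be made infinite. Indeed, by Kirby and Siebenmann~\cite{KS}, the mapping cylinder of a homeomorphism $X\to X'$ of closed smooth $4$-manifolds can be smoothed relative to its boundary if and only if the Casson--Sullivan invariant of the homeomorphism vanishes, and this invariant lies in the finite group $H^3(X;\Z/2)$. Homeomorphisms of orientable $4$-manifolds with non-zero Casson--Sullivan invariant were constructed by Galvin~\cite{Galvin}, following \cite{CS71,Scharlemann}. In Theorem~\ref{th:2}, \emph{every} homeomorphism $X_k\to X_l$ with $k\ne l$ has non-zero invariant.

\begin{remark}
Exotic knotting in $S^4$ is not itself the point of Theorem~\ref{th:1}. Non-orientable examples were found in \cite{FKV,Miyazawa}, and a smoothly knotted $2$-sphere with infinite cyclic knot group has been announced in~\cite{OpenAI}. Also, if (b) is dropped, there are simpler non-isotopic pairs that satisfy (a): the spun and the turned torus of a non-trivial knot~\cite{Boyle93} differ by a full twist of a solid torus that contains the projection. Our surfaces have large genus. We do not decide whether virtually isotopic classical $2$-spheres are isotopic, and we do not treat the Legendrian question.
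\end{remark}

The virtual isotopy in Theorem~\ref{th:1} passes from $S^3$ to the Poincar\'e sphere by surgeries on one side of the projection of the surface, and returns to $S^3$ by surgeries on the other side. As a result the Rochlin invariant of a Seifert manifold changes. For knotted $2$-spheres this number is a knot invariant~\cite{Ruberman}, but in positive genus it depends on choices. In section~\ref{s:2} we introduce a class of \emph{taut} surface knots, and in section~\ref{s:3} we show that for these the dependence can be removed. Section~\ref{s:4} deduces the theorems from Lemmas~\ref{l:N} and~\ref{l:taut}, which are proved in sections~\ref{s:5} and~\ref{s:6}.

\section{A reformulation of Theorem~\ref{th:1}}\label{s:2}

Manifolds are oriented and, unless we say otherwise, smooth. Homology has integer coefficients unless others are shown. Put $\Lambda=\Z[t,t^{-1}]$.

Let $X$ be a compact manifold with a class $\tau\in H^1(X;\Z)$. We write $\tilde X$ for the associated $\Z$-covering, possibly non-connected, and $t$ for the generator of its deck group. Put
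\[
\cH_*(X)=H_*(\tilde X)\otimes_\Lambda \Q(t),
\]
and similarly for pairs. We will use two standard facts.
\begin{enumerate}
\item[(H1)] $\cH_*(R\times S^1)=0$ if $\tau$ is non-zero on the circle factor.
\item[(H2)] $\cH_*(X,X')=0$ if $H_*(X,X';\Q)=0$. Indeed, the rank of a matrix over $\Lambda$ cannot increase when we put $t=1$.
\end{enumerate}
If $\dim X=4$, the formula $\lambda(x,y)=\sum_k (x\cdot t^ky)\,t^k$ defines a hermitian form on $H_2(\tilde X)$ and on $\cH_2(X)$. The latter form is non-singular when $\cH_*(\partial X)=0$. A subspace $\cL$ is \emph{Lagrangian} if $\cL^\perp=\cL$. We denote by $\cS(X)\subset \cH_2(X)$ the subspace spanned by the classes of maps $S^2\to \tilde X$.

Let $F\subset S^4$ be a surface knot with exterior $E$, and let $\tau$ be the linking number with $F$. We identify $\partial E$ with $F\times S^1$ so that $\tau$ vanishes on $F\times \mathrm{pt}$; this determines the trivialization of the normal bundle up to homotopy. Let $K(F)$ be the kernel of the resulting homomorphism $\pi_1F\to\pi_1E$.

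\begin{lemma}\label{l:rank}
Let $F$ have genus $g$, and let $X$ be either $E$ or $E\cup (U\times S^1)$, where $U$ is a handlebody with boundary $F$. Then $\cH_2(X)$ has dimension $2g$, and $\lambda$ is non-singular on it. Classes in $H_2(\tilde X)$ whose images in $H_2(X;\Q)$ are linearly independent are linearly independent in $\cH_2(X)$.
\end{lemma}

\begin{proof}
The form is non-singular by (H1). Since $H_1(X)=\Z$, the exact sequence
\[
\cdots\to H_j(\tilde X)\xrightarrow{\,t-1\,}H_j(\tilde X)\to H_j(X)\to H_{j-1}(\tilde X)\to\cdots
\]
shows that $t-1$ is surjective on the finitely generated module $H_1(\tilde X)$. Hence $\cH_0(X)=\cH_1(X)=0$, and by duality $\dim\cH_2(X)=\chi(X)=2g$.

The map $H_3(\tilde X)\to H_3(X)$ is onto: we have $H_3(E)=0$, while in the closed case $H_3(X)$ is generated by a regular fiber of a map $X\to S^1$ representing $\tau$. Hence $t-1$ is injective on $H_2(\tilde X)$. A non-trivial relation with coefficients in $\Lambda$ can therefore be divided by $t-1$ until some coefficient is non-zero at $t=1$. It then projects to a non-trivial relation in $H_2(X)$.
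\end{proof}

\begin{definition}\label{d:taut}
A surface knot $F\subset S^4$ of positive genus is \emph{taut} if
\begin{enumerate}
\item[(T1)] $K(F)=\ker(\pi_1F\to\pi_1U)$ for an abstract handlebody $U$ with boundary $F$;
\item[(T2)] the form $\lambda$ vanishes on $\cS(E)$.
\end{enumerate}
For a taut knot we put $Z(F)=E\cup(U\times S^1)$.
\end{definition}

By Dehn's lemma, (T1) determines $U$ up to a diffeomorphism that is the identity on $F$. So $Z(F)$ depends only on $F$.

\begin{lemma}\label{l:Z}
Let $F$ be taut and $Z=Z(F)$. Then $Z$ is spin, and $\cS(Z)$ is a Lagrangian subspace of $\cH_2(Z)$. The spherical classes also span a Lagrangian subspace of $H_2(Z;\Q)$. The group $\pi_1Z=\pi_1E$ is freely indecomposable and not cyclic.
\end{lemma}

\begin{proof}
By (T1) and (H1), the inclusion $E\to Z$ induces isomorphisms on $\pi_1$ and on $\cH_*$. By Hopf's theorem, $\cS(X)$ is the kernel of $\cH_2(X)\to H_2(\pi_1X;\Q(t))$. Hence $\cS(Z)=\cS(E)$, and $\lambda$ vanishes on $\cS(Z)$. Putting $t=1$, we see that any two spheres in $Z$ have intersection number zero.

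Choose a complete system of $g$ meridian discs of $U$, and disjoint dual circles $a_1,\dots,a_g$ in $U$. The discs and null-homotopies of their boundaries in $E$ form spheres $s_1,\dots,s_g$ in $Z$. The tori $T_j=a_j\times S^1$ satisfy $T_i\cdot T_j=0$ and $s_i\cdot T_j=\delta_{ij}$. The group $H_2(Z)$ is free of rank $2g$, so these classes form a hyperbolic basis. Since $H_1(Z)$ has no torsion and the intersection form is even, $Z$ is spin. By Lemma~\ref{l:rank}, the lifts of the $s_i$ span half of $\cH_2(Z)$. This proves both assertions about Lagrangian subspaces.

By (T1), a meridian of $F$ lies in a subgroup $\Z^2$ of $\pi_1E$. In any free product decomposition such a subgroup is conjugate into one factor. The meridian normally generates $\pi_1E$, so the other factor is trivial.
\end{proof}

Let $F_0$ and $F_1$ be taut. A diffeomorphism of $S^4$ that takes $F_0$ to $F_1$ induces a diffeomorphism $Z(F_0)\to Z(F_1)$. If the exterior of a concordance from $F_0$ to $F_1$ is an $h$-cobordism, then the concordance identifies $K(F_0)$ with $K(F_1)$. Gluing $U\times S^1\times[0,1]$ to its exterior then gives an $h$-cobordism between $Z(F_0)$ and $Z(F_1)$. Thus, to prove Theorem~\ref{th:1}, it suffices to find taut knots satisfying (a) and (b) for which $Z(F_0)$ and $Z(F_1)$ are not smoothly $h$-cobordant.

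\section{The Rochlin invariant of a taut knot}\label{s:3}

The Rochlin invariant $\mu(Y)\in\Z/16$ of a closed spin $3$-manifold $Y$ is the signature of any compact spin $4$-manifold with spin boundary $Y$. It equals $8$ for the Poincar\'e sphere and $\pm2$ for the lens space $L(3,1)$.

Let $X$ be a compact connected $4$-manifold with a primitive class $\tau$. A \emph{cut} of $X$ is a smooth function $f\colon\tilde X\to\R$ such that $f(tx)=f(x)+1$ and $0$ is a regular value of $f$ and of $f|\partial\tilde X$. Its \emph{cross-section} is the compact $3$-manifold $Y=f^{-1}(0)$, which we identify with its image in $X$. Its \emph{slab} is the open set $\{0<f<1\}$. Cuts of $\partial X$ are defined in the same way. A cut is \emph{adapted} to a subspace of $\cH_2(X)$ if the subspace is spanned by classes of cycles that lie in the slab.

\begin{lemma}\label{l:exist}
Let $x_1,\dots,x_m\in H_2(\tilde X)$ be classes such that all the Laurent polynomials $\lambda(x_i,x_j)$ are constant. Then every cut of $\partial X$ extends to a cut of $X$ whose slab contains cycles representing $x_1,\dots,x_m$.
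\end{lemma}

\begin{proof}
Represent the classes by closed connected immersed surfaces $G_i$ in the interior of $\tilde X$ whose projections to $X$ are in general position. Suppose that $G_i$ meets $t^kG_j$ for some $k\neq0$; here $i=j$ is allowed. Since $x_i\cdot t^kx_j=0$, there are two intersection points of opposite signs. Join them by an arc on $t^kG_j$ whose projection is embedded and avoids the other double points. Replace two small discs of $G_i$ by the normal circle bundle of $t^kG_j$ over this arc. The new surface is connected and represents $x_i$, and the number of double points in $X$ has dropped by two.

After finitely many steps the set $G=\bigcup G_i$ is disjoint from its translates. The condition $f(tx)=f(x)+1$ is convex. So a partition of unity on $X$ gives a function that satisfies it, has the given boundary values, and equals $1/2$ near $G$. A small perturbation makes $0$ a regular value.
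\end{proof}

In particular, every Lagrangian subspace has an adapted cut.

\begin{lemma}\label{l:indep}
Let $Z$ be a closed connected spin $4$-manifold with a primitive class $\tau$, and let $\cL\subset\cH_2(Z)$ be Lagrangian. Then the cross-sections of all cuts adapted to $\cL$ have the same Rochlin invariant.
\end{lemma}

\begin{proof}
Let $f$ and $f'$ be adapted cuts with cross-sections $Y$ and $Y'$. Let $x_i$ and $x_j'$ be finite families of cycles in the respective slabs, each spanning $\cL$. There are Laurent polynomials $p\ne0$ and $q_{ji}$ such that
\begin{equation}\label{eq:rel}
p\,x'_j=\sum_i q_{ji}\,x_i\quad\text{in }\cH_2(Z).
\end{equation}
The function $f-f'$ is bounded. Hence, for a large integer $r$, the set $Q=\{f\ge0,\ f'\le r\}$ is a compact spin cobordism from $Y$ to $Y'$. We show that its signature is zero.

There is a constant $c$, independent of $r$, with the following property. If $|k-r|>c$, then each cycle $t^kx_i$ lies either in the interior of $Q$ or outside $Q$. If $|k|>c$, the same is true of each $t^kx'_j$. Let $\cI\subset H_2(Q;\Q)$ be spanned by those cycles $t^kx_i$ and $t^kx'_j$ that lie in the interior of $Q$. The intersection form of $Q$ vanishes on $\cI$, since $\lambda$ vanishes on $\cL$.

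Let $v\in \cI^\perp\subset H_2(Q;\Q)$. Then $\lambda(v,x_i)$ involves only powers $t^k$ with $|k-r|\le c$, and $\lambda(v,x'_j)$ involves only powers with $|k|\le c$. By \eqref{eq:rel},
\[
p(t^{-1})\,\lambda(v,x'_j)=\sum_i q_{ji}(t^{-1})\,\lambda(v,x_i).
\]
If $r$ is large compared with $c$ and with the exponents in $p$ and $q_{ji}$, the two sides have no power of $t$ in common. So $\lambda(v,x'_j)=0$ for all $j$, and the image of $v$ in $\cH_2(Z)$ lies in $\cL^\perp=\cL$. It follows that the intersection form of $Q$ vanishes on all of $\cI^\perp$. The signature of $Q$ equals that of the induced form on $\cI^\perp/\cI$, which is zero.
\end{proof}

We denote this common value by $\rho(Z,\tau,\cL)\in\Z/16$. If $\cS(Z)$ is Lagrangian, we put $\rho(Z,\tau)=\rho(Z,\tau,\cS(Z))$. It changes sign when we reverse the orientation of $Z$ or replace $\tau$ by $-\tau$.

\begin{lemma}\label{l:hcob}
Let $W$ be a smooth spin $h$-cobordism from $Z_0$ to $Z_1$, where $Z_0$ and $Z_1$ are closed connected $4$-manifolds, and let $\tau\in H^1(W;\Z)$ be primitive. If $\cS(Z_0)$ and $\cS(Z_1)$ are Lagrangian, then $\rho(Z_0,\tau)=\rho(Z_1,\tau)$.
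\end{lemma}

\begin{proof}
By handle trading, $W$ has a decomposition with only $2$-handles and $3$-handles, say $m$ of each; see \cite[Section 7.1]{FQ}. Let $Z$ be the level between them. Let $\alpha_i\in H_2(\tilde Z)$ be lifts of the belt spheres of the $2$-handles, and $\beta_j$ lifts of the attaching spheres of the $3$-handles. Then $\lambda(\alpha_i,\alpha_j)=\lambda(\beta_i,\beta_j)=0$. The matrix $\lambda(\alpha_i,\beta_j)$ is invertible over $\Lambda$, because $H_*(\tilde W,\tilde Z_0)=0$. After replacing the $\beta_j$ by $\Lambda$-linear combinations, we may assume that $\lambda(\alpha_i,\beta_j)=\delta_{ij}$. Let $\cA,\cB\subset\cH_2(Z)$ be the spans of the two families. The map $\iota\colon \cH_2(Z)\to\cH_2(W)$ vanishes on both.

The attaching circles of the $2$-handles are null-homotopic in $Z_0$, so they form a trivial link in a $4$-ball. Thus $Z=Z_0\,\#\,m(S^2\times S^2)$ and $\cA^\perp=\cH_2(Z_0)\oplus\cA$. Since $Z_0\to W$ is a homotopy equivalence, we have
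\[
\cL_0:=\cS(Z_0)\oplus\cA=\cA^\perp\cap\iota^{-1}\cS(W),
\]
and this subspace is Lagrangian. Take a cut of $Z_0$ adapted to $\cS(Z_0)$. After an ambient isotopy, the $4$-ball lifts into the slab, away from the cycles that span $\cS(Z_0)$. We then get a cut of $Z$ that is adapted to $\cL_0$ and has the same spin cross-section. Hence $\rho(Z_0,\tau)=\rho(Z,\tau,\cL_0)$. Turning $W$ upside down, we get $\rho(Z_1,\tau)=\rho(Z,\tau,\cL_1)$, where $\cL_1=\cB^\perp\cap\iota^{-1}\cS(W)$.

Put $\cL'=(\cA+\cB)^\perp\cap\iota^{-1}\cS(W)$. Since $\cA^\perp=\cA\oplus(\cA+\cB)^\perp$, we have $\cL_0=\cA\oplus\cL'$; similarly $\cL_1=\cB\oplus\cL'$. Choose classes $x_l\in H_2(\tilde Z)$ that span $\cL'$. All values of $\lambda$ on the classes $\alpha_i,\beta_j,x_l$ are $0$ or $1$. By Lemma~\ref{l:exist}, there is a single cut adapted to both $\cL_0$ and $\cL_1$. Hence $\rho(Z,\tau,\cL_0)=\rho(Z,\tau,\cL_1)$.
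\end{proof}

For a taut knot we put $\rho(F)=\rho(Z(F),\tau)$. This does not depend on the spin structure: the two spin structures on $Z(F)$ differ by $\tau$ modulo $2$, so they agree on every cross-section.

We will change $\rho$ by $8$. Since we want to disregard orientations, the values $\rho=\pm4$ are exceptional. The next lemma lets us avoid them.

\begin{lemma}\label{l:sum}
Let $F$ be taut, and let $J$ be the $2$-twist spun trefoil. Then $F\# J$ is taut, and $\rho(F\#J)=\rho(F)\pm2$.
\end{lemma}

\begin{proof}
The exterior of $F\#J$ is the union of $E$ and the exterior $E_J$ of $J$ along a neighborhood $D^2\times S^1$ of a meridian in their boundaries. The inclusion $D^2\times S^1\to E_J$ is a homology equivalence, and so it admits a retraction. Therefore the new exterior retracts onto $E$, and by (H2) it has the same $\cH_2$. It follows that $K(F)$ and $\cS(E)$ do not change, and $F\#J$ is taut.

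The manifold $Z(F\#J)$ is obtained from $Z(F)$ by replacing a neighborhood $D^3\times S^1$ of a meridian with $E_J$. Apply Lemma~\ref{l:exist} to the complement of this neighborhood, to spheres that span $\cS(E)$, and to a cut of the boundary with cross-section $S^2\times\mathrm{pt}$. The resulting cut extends over $D^3\times S^1$ with cross-section a ball. It also extends over $E_J$, which fibers over the circle with fiber the punctured $L(3,1)$ by~\cite{Zeeman}. We obtain adapted cuts with cross-sections $Y$ and $Y\#\pm L(3,1)$.
\end{proof}

\section{Proof of Theorems~\ref{th:1} and \ref{th:2}}\label{s:4}

Suppose that a compact $3$-manifold $N$ has two boundary components. Let handlebodies $A_0,A_1$ fill the first one and handlebodies $B_0,B_1$ fill the second one, so that $S^3_i=N\cup A_i\cup B_i$ is a $3$-sphere for $i=0,1$. We then have two standard $4$-spheres
\[
S^4_i=(N\times I)\cup C_i,\qquad C_i=D_-\cup\big((A_i\sqcup B_i)\times I\big)\cup D_+ .
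\]

\begin{lemma}\label{l:N}
There are $N,A_i,B_i$ as above, with $N$ connected, such that
\begin{enumerate}
\item[(i)] $V=N\cup B_0$ is a handlebody, $V\cup A_0$ is a standard Heegaard splitting of $S^3_0$, and $P=V\cup A_1$ is the Poincar\'e sphere;
\item[(ii)] the maps $H_1(\partial V)\to H_1(A_i)$, $i=0,1$, have the same kernel, and the map $H_1(B_0)\to H_1(V)$ is zero;
\item[(iii)] $S^3_0$, $P$ and $S^3_1$ induce the same spin structure on $N$;
\item[(iv)] the identity map of $N\times I$ extends to a homeomorphism $h\colon S^4_0\to S^4_1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:taut}
For $N$ as in Lemma~\ref{l:N}, there is a surface knot $F$ in the interior of $N\times I$ that is homologous in $N\times I$ to $\partial V\times 0$ and is taut as a knot in $S^4_0$.
\end{lemma}

We assume these two lemmas for the rest of the section.

\begin{proof}[Proof of Theorem~\ref{th:1}]
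Let $F_i$ be the surface $F$ of Lemma~\ref{l:taut} regarded as a knot in $S^4_i$. By Lemma~\ref{l:sum}, after tying a local knot in $F$ if necessary, we may assume that $\rho(F_0)\ne\pm4$.

Any regluing of a handlebody can be realized by integral surgeries in its interior~\cite{Lickorish}. The projection of $F$ lies in $N$, so the passage from $S^3_0$ through $P$ to $S^3_1$ is a sequence of elementary modifications. This proves (a).

Identify $S^4_0$ and $S^4_1$ with $S^4$, preserving orientations. The homeomorphism $h$ takes $F_0$ to $F_1$, preserves orientation, and is a diffeomorphism on an open set. After composing it with a smooth ambient isotopy we may assume that it fixes a ball pointwise. It is then isotopic to the identity by the Alexander trick. This proves (b).

We return to the original $h$, which is the identity on $N\times I$. It shows that $F_1$ is taut, with the same framing and the same handlebody $U$ as $F_0$. Write
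\[
Z_i=Z(F_i)=Z^\circ\cup C_i,
\]
where $Z^\circ$ is the union of $U\times S^1$ and the exterior of $F$ in $N\times I$. Then $h$ gives a homeomorphism $Z_0\to Z_1$ that is the identity on $Z^\circ$ and preserves $\tau$. Give $Z_i$ the spin structure that agrees with that of $S^4_i$ on the exterior of $F_i$. By (iii), the two structures agree on $Z^\circ$. We claim that
\begin{equation}\label{eq:8}
\rho(F_1)=\rho(F_0)+8 .
\end{equation}

The manifold $C_0$ is homotopy equivalent to the suspension of $A_0\sqcup B_0$, that is, to a wedge of one circle and several $2$-spheres. Hence $\cH_2(C_0)$ is spanned by spherical classes, and its image in $\cH_2(Z_0)$ is orthogonal to $\cS(Z_0)$. By duality and the exact sequence of the pair $(Z_0,Z^\circ)$, the orthogonal complement of this image is the image of $\cH_2(Z^\circ)$. So there are classes $x_l\in H_2(\tilde Z^\circ)$ that span $\cS(Z_0)$. They satisfy $\lambda(x_k,x_l)=0$ and, in view of $h$, they also span $\cS(Z_1)$.

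Since $F$ is homologous to $\partial V\times0$, the restriction of $\tau$ to $C_i$ is dual to $A_i\times 0$. Collapsing the collar $A_i\times I$ onto a circle, we get cuts of $C_0$ and $C_1$ that have cross-sections $A_0\times0$ and $A_1\times 0$ and coincide on the common boundary. By Lemma~\ref{l:exist}, this cut of the boundary extends to a cut of $Z^\circ$ whose slab carries the classes $x_l$. Let $Y^\circ$ be its cross-section. We have obtained adapted cuts of both manifolds $Z_i$, so
\[
\rho(F_i)=\mu(Y^\circ\cup A_i).
\]

Let $R$ be any compact spin $3$-manifold whose boundary is $\partial V$, with the orientation and the spin structure that come from $V$. Attach $R\times I$, $A_0\times I$ and $A_1\times I$ to $\partial V\times D^2$ along the products of $\partial V$ with three disjoint arcs of $\partial D^2$. This gives a spin cobordism from $(R\cup A_0)\sqcup(-A_0\cup A_1)$ to $R\cup A_1$. By Wall's formula~\cite{Wall69}, its signature is, up to sign, the Maslov index of the kernels of the three maps from $H_1(\partial V;\R)$ to the homology of $R$, $A_0$ and $A_1$. Two of these kernels coincide by (ii), so the index is zero. Thus
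\[
\mu(R\cup A_1)-\mu(R\cup A_0)=\mu(-A_0\cup A_1)
\]
does not depend on $R$. Taking $R=Y^\circ$ and then $R=V$, we find that $\rho(F_1)-\rho(F_0)=\mu(P)-\mu(S^3)=8$. This proves \eqref{eq:8}; orientation conventions play no role, as $8=-8$ in $\Z/16$.

Since $\rho(F_0)\ne\pm4$, we get $\rho(F_1)\neq\pm\rho(F_0)$. An $h$-cobordism between $Z_0$ and $Z_1$ would be spin and would identify the generators of $H^1(Z_i;\Z)=\Z$ up to sign. By Lemma~\ref{l:hcob} there is none, with either orientation. As explained in section~\ref{s:2}, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:2}]
Let $X_k$ be the connected sum of $k$ copies of $Z_1$ and $n-k$ copies of $Z_0$. These spin manifolds are homeomorphic. For $1\le j\le n$, let $\tau_j\in H^1(X_k;\Z)$ equal $\tau$ on the $j$-th summand and zero on the others.

For the class $\tau_j$, the space $\cH_2(X_k)$ is the orthogonal sum of $\cH_2$ of the $j$-th summand and the spaces $H_2(Z_i)\otimes\Q(t)$ of the other summands. Every spherical class is a sum of spherical classes of the summands. So $\cS(X_k)$ is Lagrangian by Lemma~\ref{l:Z}. Performing the connected sums inside the slab of an adapted cut of the $j$-th summand, we get an adapted cut of $X_k$. Hence, for any spin structure, $\rho(X_k,\tau_j)=\rho(F_i)$ if the $j$-th summand is $Z_i$.

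An $h$-cobordism between $X_k$ and $X_l$ identifies their fundamental groups. By Lemma~\ref{l:Z} and the Kurosh theorem, it matches up the conjugacy classes of the $n$ free factors, and therefore the classes $\pm\tau_j$. By Lemma~\ref{l:hcob}, the number of indices $j$ with $\rho(\,\cdot\,,\tau_j)=\pm\rho(F_1)$ is the same for both manifolds. Hence $k=l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:3}]
If $X_k\times\R$ is diffeomorphic to $X_l\times \R$, then the region between a slice $X_k\times\mathrm{pt}$ and a distant slice $X_l\times \mathrm{pt}$ is an $h$-cobordism, so $k=l$.

For the second assertion we may assume that $n\ge2$, discarding a manifold if necessary. Then $\pi_1X_k$ is a non-trivial free product and has trivial center. A diffeomorphism $X_k\times S^1\to X_l\times S^1$ preserves the centers of the fundamental groups, so it takes $\pi_1X_k$ to the graph of a homomorphism $\pi_1X_l\to\Z$. After composition with a diffeomorphism of the form $(x,\theta)\mapsto(x,\theta+\varphi(x))$, this homomorphism is zero. The diffeomorphism then lifts to the products with $\R$.
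\end{proof}

\section{Proof of Lemma~\ref{l:N}}\label{s:5}

\begin{proof}[Proof of parts (i)--(iii)]
We begin with the familiar fact that a homology sphere is obtained from $S^3$ by a homologically trivial regluing of a Heegaard splitting; compare~\cite{BC}. Take a Heegaard splitting $P=V\cup A_1$, of genus $g$, and a standard splitting $S^3=V\cup A_0$. The kernels of $H_1(\partial V)\to H_1(A_i)$ are Lagrangian direct complements to the kernel of $H_1(\partial V)\to H_1(V)$. Two such complements differ by a symmetric integer matrix, and every symmetric matrix is realized by a product of twists along discs in $V$. So, after changing the gluing of $A_0$ by a diffeomorphism of $V$, we may assume that the two kernels coincide.

The quadratic form on $H_1(\partial V;\Z/2)$ defined by the spin structure of $V\cup A_i$ vanishes on the kernels for both handlebodies, and this determines it. Hence $S^3$ and $P$ induce the same spin structure on $\partial V$, and therefore on $V$.

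Push a spine of $A_1$, which is a wedge of $g$ circles, into the interior of $V$ by an isotopy of $P$. Sliding an arc of one of these circles across a meridian disc of $A_1$ is again an isotopy in $P$. It changes the class of the circle in $H_1(V)$ by the boundary of the disc, with either sign. These boundaries generate $H_1(V)$, since $H_1(P)=0$. So we can make all the circles null-homologous in $V$. We obtain a diffeomorphism $\psi$ of $P$, isotopic to the identity, such that $B_0=\psi(A_1)$ lies in the interior of $V$ and $H_1(B_0)\to H_1(V)$ is zero.

Put $N=V\setminus\operatorname{int}B_0$. Then $N\cup A_1=\psi(V)$. Let $B_1$ be a copy of $A_0$ attached to $\psi(V)$ by means of $\psi$. Then $S^3_1=\psi(V)\cup B_1$ is a $3$-sphere, and it induces the same spin structure on $\psi(V)$ as $P$ does. Parts (i)--(iii) follow.
\end{proof}

\begin{lemma}\label{l:C}
For $i=0,1$ we have $C_i\simeq S^1\vee\bigvee^{2g}S^2$, and the form $\lambda$ on the second homology of the universal covering $\tilde C_i$ is zero.
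\end{lemma}

\begin{proof}
The first assertion holds because $C_i$ is homotopy equivalent to the suspension of $A_i\sqcup B_i$.

Since $H_1(B_0)\to H_1(V)$ is zero, all linking numbers between $A_0$ and $B_0$ in $S^3_0$ vanish. So do those between $A_1$ and $B_0$ in $P$. The latter means that $H_1(A_1)\to H_1(N\cup A_1)$ is zero, so the linking numbers between $A_1$ and $B_1$ in $S^3_1$ vanish as well.

For a knot $c$ in $A_i$ or $B_i$, cap off the annulus $c\times I$ by singular discs in $D_\pm$. The lifts of these spheres generate $H_2(\tilde C_i)$. Consider two of them, defined by disjoint knots $c$ and $c'$. If the knots lie in different handlebodies, the spheres meet only in $D_-$ and $D_+$. The algebraic number of intersections in each ball is $\pm\operatorname{lk}(c,c')=0$, so $\lambda$ vanishes on this pair. If both knots lie in one handlebody, say $A_i$, the spheres lie in $D_-\cup(A_i\times I)\cup D_+$. This manifold is simply connected, and its intersection form is zero because it lies in $S^4$. Again $\lambda$ vanishes.
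\end{proof}

For part (iv) we use two theorems of Freedman and Quinn.
\begin{itemize}
\item If two closed oriented topological $4$-manifolds have fundamental group $\Z$ and equal Kirby--Siebenmann invariants, then every isometry of their intersection forms over $\Lambda$ is induced by a homeomorphism \cite[Theorem 10.7A]{FQ}; see also~\cite{SW}.
\item A compact $5$-dimensional topological $h$-cobordism with fundamental group $\Z$ that is a product over the boundary has a product structure extending the given one \cite[Theorem 7.1A]{FQ}. Here we use that $\Z$ is a good group with trivial Whitehead group.
\end{itemize}

\begin{proof}[Proof of part (iv)]
Let $X=C_0\cup-C_1$, glued along the common boundary $\partial(N\times I)$. Both homomorphisms $\pi_1\partial(N\times I)\to\pi_1C_i=\Z$ are given by the intersection number with $\partial V\times0$, and they are onto. Hence $\pi_1X=\Z$. By (iii), the manifold $X$ is spin.

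Put $M_i=H_2(\tilde C_i)\cong\Lambda^{2g}$. By excision and duality, $H_j(\tilde X,\tilde C_0)\cong H^{4-j}(C_1;\Lambda)$. By Lemma~\ref{l:C}, this module is torsion for $j=3$, and it is the dual module $M_1^*$ for $j=2$. So the sequence of the pair gives an exact sequence
\[
0\to M_0\to H_2(\tilde X)\to M_1^*\to0,
\]
in which the map to $M_1^*$ is given by $\lambda$. The same holds with the indices exchanged. Since $\lambda$ vanishes on $M_1$, we have $M_1\subset M_0$ in $H_2(\tilde X)$, and by symmetry $M_0=M_1$.

Choose a basis $u_1,\dots,u_{2g}$ of $M_0$. By the exact sequence, it extends to a basis of $H_2(\tilde X)$ by elements $v_j$ with $\lambda(u_i,v_j)=\delta_{ij}$. Since $X$ is spin, the symmetric Laurent polynomials $\lambda(v_j,v_j)$ are even at $t=1$, so their constant terms are even. Therefore $\lambda(v_i,v_j)=q_{ij}(t)+q_{ji}(t^{-1})$ for some $q_{ij}\in\Lambda$. Replacing $v_i$ by $v_i-\sum_jq_{ij}u_j$, we make the basis hyperbolic.

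By the first theorem, $X$ is homeomorphic to the boundary of
\[
W=(S^1\times D^4)\,\natural\,2g\,(S^2\times D^3)
\]
in such a way that the $u_j$ become the spheres $S^2\times\mathrm{pt}$. These form a basis of $H_2(\tilde W)$, and also a basis of both $M_0$ and $M_1$. Hence both inclusions $C_i\to W$ are homotopy equivalences. Thus $W$ is a topological $h$-cobordism from $C_0$ to $C_1$ relative to the boundary. By the second theorem, the identity map of $\partial(N\times I)$ extends to a homeomorphism $C_0\to C_1$.
\end{proof}

\section{Proof of Lemma~\ref{l:taut}}\label{s:6}

We work in $S^4_0$ and write $\Omega$ for the interior of $N\times I$. The boundary of $C_0$ is connected, and $\pi_1\partial C_0\to\pi_1C_0$ is onto. Hence, for a surface link $L\subset\Omega$, every path in $S^4_0\setminus L$ with ends in $\Omega$ is homotopic, relative to its ends, to a path in $\Omega\setminus L$. For this reason all the constructions below can be carried out inside $\Omega$.

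Let $G$ be a component of an oriented surface link with exterior $E$. We identify the corresponding component of $\partial E$ with $G\times S^1$ so that loops in $G\times\mathrm{pt}$ do not link $G$, and put $K(G)=\ker(\pi_1G\to\pi_1E)$. The kernel of $\pi_1(G\times S^1)\to\pi_1E$ is $K(G)\times1$. So a loop belongs to $K(G)$ as soon as one of its lifts to $G\times S^1$ is null-homotopic in $E$. We call $G$ \emph{compressible} if $K(G)$ contains $\ker(\pi_1G\to\pi_1U)$ for some abstract handlebody $U$ with boundary $G$.

We use two operations. Neither changes the homology class of the link in $\Omega$.

The first is attaching an oriented \emph{tube} along an arc with ends on the link; see~\cite{Boyle88}. Any two positive meridians $x,y\in\pi_1E$, together with their paths to the base point, define such an arc. Up to homotopy, the new exterior is obtained from $E$ by removing a neighborhood of the arc, which does not affect $\pi_1$, and attaching a $2$-cell along $xy^{-1}$. A \emph{braid tube} between $x$ and $y$ is the tube defined by the meridians $y$ and $(xy)x(xy)^{-1}$. It imposes the relation of the braid group
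\[
\Br=\langle x,y\mid xyx=yxy\rangle .
\]
The standard homomorphism $\Br\to SL_2(\Z)$ shows that $xy^{-1}$ has infinite order, and that no non-zero power of $x$ is a power of $y$.

The second operation is the \emph{rim surgery} of Fintushel and Stern~\cite{FS} along a simple closed curve $c\subset G$. It replaces a neighborhood $S^1\times(D^3,D^1)$ of $c$ by the product of $S^1$ and an arc tied in a trefoil. Let $T$ be the exterior of the trefoil, and split $\partial T$ into two meridional annuli $\sigma$ and $\sigma'$. The new exterior is
\[
E'=E\cup_{S^1\times\sigma}(S^1\times T),
\]
where $S^1\times\sigma$ is identified with a neighborhood of the torus $c\times S^1$ in $\partial E$. Here the first factor goes to $c\times\mathrm{pt}$ and the core of $\sigma$ goes to the meridian of $G$. There is a retraction $T\to\sigma$ that maps $\sigma'$ homeomorphically onto $\sigma$. It gives a retraction $E'\to E$, which we use to identify the new component with $G$.

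\begin{lemma}\label{l:rim}
Perform rim surgeries along disjoint curves $c_1,\dots,c_m\subset G$. Let $E'$ be the new exterior and $K'(G)$ the new kernel.
\begin{enumerate}
\item[(i)] The inclusion $E\to E'$ is injective on $\pi_1$. For any class $\tau$ it induces isomorphisms $\cH_2(E)\to\cH_2(E')$ and $\cS(E)\to\cS(E')$.
\item[(ii)] We have $K'(G)\subset K(G)\cap\ker\kappa$, where $\kappa$ is the homomorphism from $\pi_1G$ to the free group of rank $m$ that records the crossings of a loop with $c_1,\dots,c_m$.
\item[(iii)] A loop in $K(G)$ that misses the curves $c_j$ belongs to $K'(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H_*(T,\sigma)=0$, part (i) follows from (H2) and the retraction. The retraction also gives $K'(G)\subset K(G)$. Part (iii) holds because $E\subset E'$.

The image of $\pi_1(c_j\times S^1)$ in $\pi_1E$ is $\langle c_j\rangle\times\Z$, where $\langle c_j\rangle$ is a finite or infinite cyclic group and $\Z$ is generated by the meridian. So $\pi_1E'$ is obtained from $\pi_1E$ by amalgamating the groups $\langle c_j\rangle\times\pi_1T$ along these subgroups. Let $E''\subset E'$ be the union of $E$ and the $m$ copies of $S^1\times\partial T$. Its fundamental group has the same description, with $\pi_1\partial T$ in place of $\pi_1T$. Since $\partial T$ is incompressible, the normal form theorem for amalgams shows that $\pi_1E''\to\pi_1E'$ is injective.

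Now $\partial E'\subset E''$. There is a map from $E''$ to a wedge of $m$ circles that collapses $E$ and wraps the interval factor of the $j$-th copy of $S^1\times\sigma'$ around the $j$-th circle. On $\pi_1G$ it induces $\kappa$. Hence $K'(G)\subset\ker\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:taut}]
We start with an unknotted surface parallel to $\partial V$. In Step~1 we add components that make the whole form $\lambda$ vanish. In Steps~2--4 we turn this link into a knot, keeping the form zero on spherical classes. Step~5 arranges (T1).

\smallskip\noindent\emph{Step 1. Auxiliary components.}
Take a collar $\partial V\times[0,3]$ of $\partial V$ in $N$. Let $\Sigma$ be the surface $\partial V\times\{2\}$, placed at height $0\in I$. It is unknotted of genus $g$. Let $E_\Sigma$ be its exterior and $\tau$ the linking number with $\Sigma$. Call a link $\Sigma\cup G_1\cup\dots\cup G_g\subset\Omega$ \emph{marked} if $\tau$ vanishes on all loops in the $G_i$ and the classes $[G_i]$ are independent in $H_2(E_\Sigma;\Q)$.

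If $E$ is the exterior of a marked link, then
\begin{equation}\label{eq:zero}
\lambda=0\quad\text{on }\cH_2(E).
\end{equation}
Indeed, the $G_i$ lift to closed surfaces in $\tilde E_\Sigma$. All the lifts are disjoint and have trivial normal bundles. By Lemma~\ref{l:rank} they span a Lagrangian subspace of $\cH_2(E_\Sigma)$. A cycle in $\tilde E$ is orthogonal to this subspace, so its class belongs to it. Since intersection numbers in $\tilde E$ can be computed in $\tilde E_\Sigma$, we get \eqref{eq:zero}.

To construct a marked link, let $a_i,b_i\subset\partial V$ be the curves of the standard Heegaard diagram, with $a_i$ bounding a disc in $A_0$ and $b_i$ bounding a disc in $V$. By Lemma~\ref{l:N}(ii), the curve $b_i$, pushed into $N$, links no cycle of $A_0\sqcup B_0$. So it is null-homologous in $N$, and $b_i$ is the boundary of a connected properly embedded surface in $N$. We take this surface to be a product in the collar. Let $R_i$ be the result of removing $b_i\times[0,1)$ from it. Choose heights $0<h_1<\dots<h_g<1$, and put
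\[
G_i=\partial\big(R_i\times[-h_i,h_i]\big)\subset\Omega,
\]
with corners rounded. These surfaces are disjoint, because $\partial R_j\cap R_i=\emptyset$ for $i\ne j$. The surface $G_i$ meets $S^3_0\times0$ only in the curve $b_i\times\{1\}$. So it misses the handlebody that $\Sigma$ bounds in $V\times0$, and $\tau$ vanishes on its loops. On the other side of $\Sigma$, the copy of $a_i$ on $\Sigma$ bounds a disc that meets $G_i$ transversely in one point and misses the other $G_j$. Hence the link is marked. The disc also shows that each $G_i$ has a meridian $y_i$ that commutes with a fixed meridian $m_0$ of $\Sigma$.

Since $\pi_1E_\Sigma=\Z$, the group of the link is generated by $m_0$ and finitely many conjugates $wy_iw^{-1}$. Multiplying $w$ on the right by a power of $m_0$, we may assume that $\tau(w)=0$. Attach tubes to $G_i$ that impose the relations $wy_iw^{-1}=y_i$ for these $w$, and also for $w=y_1,\dots,y_g$. The tubes run along loops on which $\tau$ vanishes, so the link is still marked. Its group is now abelian. The copies of the curves $b_i$ on $\Sigma$ do not link any $G_j$, because $b_i\cdot b_j=0$. So they lie in $K(\Sigma)$, and $\Sigma$ is compressible.

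\smallskip\noindent\emph{Step 2. Rim surgery on the auxiliary components.}
On each $G_i$ choose simple closed curves that form a basis of $H_1(G_i)$, and perform rim surgeries along them, one at a time. The link stays marked and $\Sigma$ stays compressible. By Lemma~\ref{l:rim}(ii), every loop in $K(G_i)$ is now null-homologous in $G_i$.

Let $E_2$ be the exterior of this link. Let $Q_i$ be the image of $\pi_1G_i$ in $\pi_1E_2$, and $\eta_i$ the corresponding meridian of $G_i$.

\smallskip\noindent\emph{Step 3. Doubling.}
Inside the tubular neighborhood $G_i\times D^2$, replace $G_i$ by two parallel copies with opposite orientations. Their exterior in $G_i\times D^2$ is $G_i\times\Pi$, where $\Pi$ is a disc with two holes. The group $\pi_1\Pi$ is free on positive meridians $x,y$ of the two copies, and $\eta_i=xy^{-1}$. Join the copies by a braid tube between $x$ and $y$ that lies over a small disc of $G_i$. Call the resulting connected surface $G_i'$, and let $O_i$ be its exterior in $G_i\times D^2$. Then $\pi_1O_i=\pi_1G_i\times\Br$.

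The link $L_3=\Sigma\cup G_1'\cup\dots\cup G_g'$ has exterior $E_3=E_2\cup O_1\cup\dots\cup O_g$. From now on $\tau$ denotes the linking number with the whole link. On $E_2$ this is the previous class, since $G_i'$ is null-homologous in $G_i\times D^2$. In particular, $\tau$ vanishes on $G_i\times\partial D^2$. By van Kampen's theorem, $\pi_1E_3$ is obtained from $\pi_1E_2$ by amalgamating the groups $Q_i\times\Br$ along the subgroups $Q_i\times\langle\eta_i\rangle$. Hence $\pi_1E_2\to\pi_1E_3$ is injective. We need three properties of $L_3$.

First, \emph{every component of $L_3$ is compressible}. For $\Sigma$ this holds because $E_2\subset E_3$. The surface $G_i'$ is the boundary of the handlebody $G_i^\circ\times[0,1]$, where $G_i^\circ$ is $G_i$ minus a disc. Its peripheral subgroup in $\pi_1O_i$ is generated by the meridian and by push-offs of loops in the two copies of $G_i^\circ$, so it equals $\pi_1G_i\times\langle x\rangle$. A loop on $G'_i$ that is null-homotopic in the handlebody projects to a null-homotopic loop in $G_i$. Its lifts therefore represent powers of $x$, and one of them is null-homotopic in $O_i$.

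Second, let $m_i$, for $i\ge1$, be the meridian $x$ of $G'_i$. Then \emph{the meridians $m_0,m_1,\dots,m_g$ freely generate a free subgroup of $\pi_1E_3$}. Indeed, $\tau(m_j)=1$ for all $j$, while $\tau$ vanishes on the amalgamated subgroups. So no non-zero power of any $m_j$ lies in an amalgamated subgroup, and the assertion follows from the normal form theorem.

Third, \emph{$\lambda$ vanishes on $\cS(E_3)$}. To see this, we first show that $\lambda=0$ on $\cH_2(O_i)$. The space $\cH_*(\Pi)$ is one-dimensional and is spanned by the class of the loop $\partial D^2=xy^{-1}$. By the K\"unneth formula, $\cH_2(G_i\times\Pi)$ is spanned by tori $c\times\partial D^2$. They lie in the boundary, so the form of $G_i\times\Pi$ is zero. Let $O_i^\circ\subset G_i\times\Pi$ be the complement of a neighborhood of the core of the tube; its form is zero as well. Up to homotopy, $O_i$ is $O_i^\circ$ with a $2$-cell attached along the braid relator. The relator is non-zero in $\cH_1(\Pi)$, since its Fox derivative with respect to $x$ is $1-t+t^2$ up to a unit. So $\cH_2(O_i^\circ)\to\cH_2(O_i)$ is onto, and the form of $O_i$ is zero.

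Now take a map $S^2\to E_3$ transverse to the manifolds $G_i\times\partial D^2$. Each intersection curve is null-homotopic in $E_3$, and hence in $E_2$. By Step~2 it is null-homologous in $G_i\times\partial D^2$. The covering is trivial over $G_i\times\partial D^2$. So the class of a lift of the sphere is a sum of classes carried by $\tilde E_2$ and by the $\tilde O_i$. These pieces have disjoint interiors, and the form of each of them is zero, by \eqref{eq:zero} and the preceding paragraph. This proves the third property.

\smallskip\noindent\emph{Step 4. Joining the components.}
Represent the paths from the base point to the meridians $m_0,\dots,m_g$ by arcs in $\Omega$ that meet only at the base point. A regular neighborhood of their union is a $4$-ball $D$ that meets $L_3$ in $g+1$ trivial discs. Inside $D$ add a small unknotted sphere with meridian $z$, and attach a braid tube between $z$ and each $m_j$. We obtain a surface knot $F_4$. Its exterior is $E_4=E_{\rm out}\cup_\Theta E_{\rm in}$, where $\Theta$ is the exterior of a trivial link in $\partial D$.

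The group $\pi_1\Theta$ is free on $m_0,\dots,m_g$. It injects into $\pi_1E_{\rm out}=\pi_1E_3$ by the second property of $L_3$. It also injects into
\[
\pi_1E_{\rm in}=\langle z,m_0,\dots,m_g\mid zm_jz=m_jzm_j,\ 0\le j\le g\rangle,
\]
because this group is the amalgam of $g+1$ copies of $\Br$ along $\langle z\rangle$, and no non-zero power of $m_j$ lies in $\langle z\rangle$. Hence $\pi_1\Theta$ injects into $\pi_1E_4$.

A sphere transverse to $\Theta$ therefore meets it in curves that are null-homotopic in $\Theta$. So $\cS(E_4)$ is spanned by spheres in $E_{\rm out}$ and spheres in $E_{\rm in}$, and the two kinds are orthogonal. The form vanishes on spheres of the first kind, since $E_{\rm out}\subset E_3$. The surface $F_4\cap D$ is connected and planar. Capping it off with trivial discs, we see that $E_{\rm in}$ lies in the exterior of a knotted $2$-sphere, for which $\cH_2=0$ by Lemma~\ref{l:rank}. So the form also vanishes on spheres of the second kind, and $F_4$ satisfies (T2).

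The knot $F_4$ is compressible. Indeed, let $U$ be the boundary connected sum of the handlebodies for the components of $L_3$. Their meridians can be chosen outside $D$. Since $\pi_1E_{\rm out}=\pi_1E_3$, the push-offs of these meridians are null-homotopic in $E_{\rm out}$.

\smallskip\noindent\emph{Step 5. Fixing the handlebody.}
Let $F$ be obtained from $F_4$ by rim surgeries along a complete system of meridians $c_j$ of $U$. By Lemma~\ref{l:rim}(i), the knot $F$ satisfies (T2). For this system of curves we have $\ker\kappa=\ker(\pi_1F\to\pi_1U)$, which is the normal closure of the $c_j$. By Lemma~\ref{l:rim}(ii), this subgroup contains $K(F)$. By Lemma~\ref{l:rim}(iii), applied to parallel copies of the $c_j$, it is contained in $K(F)$. So $F$ satisfies (T1).

The genus of $F$ is at least $g>0$, so $F$ is taut. It lies in $\Omega$. Finally, it is homologous to $\Sigma$, because the surfaces $G_i'$ and the small sphere are null-homologous in $\Omega$.
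\end{proof}

\end{document}
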